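\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bB}{\mathbf B}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\def\<{\langle}
\def\>{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
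\allowdisplaybreaks
\title[Mixing Time for $k$ Columns of Kac's Walk]
{\bfseries Optimal Mixing Time for $k$ Columns of Kac's Walk via Fisher Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kac's random walk on $\SO(n)$ and prove that the total variation mixing time of its first $k$ columns has exact order $n(k+\log n)$, uniformly in $1\le k\le n$. This answers a question of Pillai, Smith and Vaikuntanathan with the optimal bound. The proof combines an integration by parts in the rotation angles with a contraction estimate in $L^{1+1/n}$. The latter shows that the walk removes R\'enyi entropy at a speed which does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

We consider the Markov chain on the rotation group $\SO(n)$ given by
\begin{equation}\label{walk}
U_t=R_tU_{t-1},\qquad R_t=\exp(\theta_tE_{e_t}),\qquad U_0=g\in\SO(n).
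\end{equation}
Here $e_t$ is uniform among the $N=\binom n2$ pairs $\{i<j\}\subset\{1,\dots,n\}$, the angle $\theta_t$ is uniform on $\mathbb T=\R/2\pi\mathbb Z$, and all these variables are independent. The matrix $E_{\{i,j\}}$ has entry $1$ at $(i,j)$, entry $-1$ at $(j,i)$, and zeros elsewhere. The chain \eqref{walk} is known as \emph{Kac's walk}. It is reversible with respect to the Haar probability measure $\pi$, and we write $P$ for its transition operator.

For $1\le k\le n$, the first $k$ columns $U_t^{(k)}$ of $U_t$ form a Markov chain on orthonormal $k$-frames. Its stationary law $\pi_k$ is the image of $\pi$, and its state space has dimension
$$D=nk-\tfrac12k(k+1)\in[nk/4,\,nk].$$
With $\|\mu-\nu\|_\TV=\sup_A|\mu(A)-\nu(A)|$, define the mixing time
$$t_{n,k}(\varepsilon)=\min\Big\{t\ge0:\ \sup_{g}\big\|\mathrm{Law}(U_t^{(k)})-\pi_k\big\|_\TV\le\varepsilon\Big\}.$$
Since $g$ is arbitrary, this is the number of steps after which $R_t\cdots R_1$, applied to any $k$ prescribed vectors, cannot be told apart from a Haar rotation. Our aim is to determine the order of $t_{n,k}$ for all $k$.

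The case $k=1$ is Kac's model of a gas \cite{Kac}, and the case $k=n$ was proposed by Hastings \cite{Has} for sampling rotations. The spectral gap of $P$ has order $1/n$ \cite{Jan} and equals $(n+2)/(2n(n-1))$ \cite{CCL,Mas}; see also \cite{Cap}. The gap alone does not bound the mixing time, because the law of $U_t^{(k)}$ has a singular part at every finite time. For $k=1$, Pillai and Smith \cite{PS1} proved that the mixing time has order $n\log n$. For $k=n$, Oliveira \cite{Oli} obtained the bound $O(n^2\log n)$ in Wasserstein distance. In total variation, the first bound is due to Diaconis and Saloff-Coste \cite{DS} and the first polynomial one to Jiang \cite{Jia}. Pillai and Smith reduced it to $O(n^4\log n)$ in \cite{PS2} and to $O(n^2\log n)$ in \cite{PS3}.

Much less is known between these two extremes. Pillai, Smith and Vaikuntanathan \cite{PSV} recently proved a mixing bound for $k$ columns in Wasserstein distance. They ask in \cite[Section 7.1]{PSV} whether it can be extended to total variation. We answer this question and find the exact order.

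\begin{theorem}\label{T:mix}
There are absolute constants $n_0$ and $C$ such that for all $n\ge n_0$, $1\le k\le n$ and $\varepsilon\in(0,1/2)$,
$$\tfrac18\,n(k+\log n)\le t_{n,k}(\varepsilon)\le C\log(1/\varepsilon)\,n(k+\log n).$$
\end{theorem}

Thus any $k\le\log n$ columns mix together in the same order of time as a single column. For $k\ge\log n$, the mixing time is comparable to the dimension $D$. For $2\le k\le n-2$, the only earlier total variation bounds that we know are those inherited from the full matrix. For $k=n$, Theorem \ref{T:mix} removes the logarithm from the bound of \cite{PS3}. We do not identify the leading constant, and we do not address cutoff.

The usual route to such results has two stages: one first brings two copies of the chain polynomially close, and then makes them coalesce. When the distance contracts at rate $1/D$, the first stage costs $D\log n$ steps. We proceed in the opposite order. We first show that after $m=O(n(k+\log n))$ steps the law is close to a measure of relative entropy $O(m)$. We then remove this entropy by means of the following estimate.

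\begin{theorem}\label{T:Lq}
There is an absolute constant $c>0$ with the following property. Let $n\ge4$ and $q=1+1/n$. For every probability density $h\in L^q(\pi)$ and every $t\ge0$,
$$\int(P^th)^q\,d\pi-1\le\sqrt n\,e^{-ct/n}\Big(\int h^q\,d\pi-1\Big).$$
\end{theorem}

Interpolating the spectral gap between $L^1$ and $L^2$ gives only a rate of order $n^{-2}$ at this value of $q$. Theorem \ref{T:Lq} says that the rate of order $1/n$, valid in $L^2$, persists down to $q=1+1/n$. It has the following consequence.

\begin{corollary}\label{C:warm}
If $n\ge4$ and a probability measure $\nu$ satisfies $\nu\le e^M\pi$, then
$$\|\nu P^t-\pi\|_\TV\le n^{3/4}\exp\Big(\frac{M-ct}{2n}\Big),\qquad t\ge0.$$
\end{corollary}

Such a measure therefore mixes in $O(M+n\log n)$ steps, whereas the spectral gap gives $O(n(M+1))$.

Several devices that we use are known. Writing an entropy as an integral of Fisher information along a commuting diffusion appears, in related settings, in \cite{CLL,Vil}. The reduction to triples of coordinates is in the spirit of \cite{Cap,CCL}. Compensating a displacement by a shift of the noise goes back to Bismut \cite{Bis}, and the regularized version below follows Hairer and Mattingly \cite{HM}. Nondegeneracy with respect to the angles is also central in \cite{Jia,PS2,PS3}.

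Section \ref{S2} sets up the operators and differentiates the walk with respect to its angles. Section \ref{S3} contains two estimates for a single step. In Section \ref{S4} we derive from them the entropy bound and the contraction of Fisher information. The three results above are proved in Section \ref{S5}.

\section{Transition operator and derivatives of the walk}\label{S2}

\subsection{Transition operator and heat semigroup}
From now on $n\ge4$, $G=\SO(n)$, and integrals without a specified measure are taken against $\pi$. We equip the space $\g$ of skew-symmetric matrices with $\<A,B\>=\frac12\tr(A^TB)$ and the associated norm $|\cdot|$. Then $(E_e)$ is an orthonormal basis, and $\Ad(U)A=UAU^{-1}$ is an isometry. We write $\|\cdot\|$ and $\|\cdot\|_\HS$ for the operator and Hilbert--Schmidt norms. For $A,B\in\g$,
\begin{equation}\label{bracket}
|[A,B]|^2\le2\|AB\|_\HS^2,\qquad \sum_e|[A,E_e]|^2=2(n-2)|A|^2 .
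\end{equation}

For a smooth function $f$ on $G$, let $\partial_Af(U)=\frac{d}{ds}f(Ue^{sA})|_{s=0}$. Define $\nabla f:G\to\g$ by $\<\nabla f,A\>=\partial_Af$, and let $\Delta=\sum_e\partial_{E_e}^2$. The walk acts on the other side:
$$\Pi_ef(U)=\int_{\mathbb T}f(e^{\theta E_e}U)\,\frac{d\theta}{2\pi},\qquad P=\frac1N\sum_e\Pi_e .$$
Hence the orthogonal projections $\Pi_e$ commute with $\nabla$, with $\Delta$ and with $Q_\sigma=e^{\sigma\Delta}$. A scalar or vector valued function is called \emph{$e$-invariant} if $\Pi_e$ fixes it. We also set
$$L_ef(U)=\frac{d}{d\theta}f(e^{\theta E_e}U)\Big|_{\theta=0}=\<\nabla f(U),U^{-1}E_eU\>,$$
so that $\sum_e(L_ef)^2=|\nabla f|^2$.

For a probability measure $\nu=h\pi$, put $\Ent(\nu)=\int h\log h$ and $I(\nu)=\int|\nabla h|^2/h$. By \eqref{bracket}, the Ricci curvature of $G$ equals $(n-2)/2$. We use the following standard facts; see \cite{BGL}. The de Bruijn identity and the Bakry--\'Emery inequality read
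\begin{equation}\label{LSI}
\frac{d}{d\sigma}\Ent(\nu Q_\sigma)=-I(\nu Q_\sigma),\qquad \Ent(\nu)\le\frac{I(\nu)}{n-2}.
\end{equation}
Let $p_\sigma$ be the heat kernel at the identity, and let $\xi$ have density $p_\sigma$. The function $p_\sigma$ is central, so $\nu Q_\sigma$ is the law of $\xi U$ when $U\sim\nu$ is independent of $\xi$. Moreover,
\begin{equation}\label{heat}
\Ee\big(\partial_A\log p_\sigma(\xi)\big)^2\le\frac{|A|^2}{2\sigma},\qquad \Ee\dist(\xi,\mathrm{Id})^2\le2N\sigma\le n^2\sigma .
\end{equation}
The first bound is the reverse Poincar\'e inequality $2\sigma|\nabla Q_\sigma f|^2\le Q_\sigma f^2$, applied at the identity to $f=\partial_A\log p_\sigma$. The second follows from the Laplacian comparison theorem.

\subsection{Derivatives with respect to the angles}
Fix $k$ and $g$. Let $H\cong\SO(n-k)$ be the subgroup that fixes the first $k$ coordinate vectors, and let $\h$ be its Lie algebra. Put $\p=\h^\perp$, and write $A=A^\p+A^\h$. Then $\dim\p=D$ and $[\h,\p]\subset\p$. Functions of the first $k$ columns are exactly the right $H$-invariant functions on $G$.

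Let $\mu_t$ be the law of $U_tO$, where $O$ is an independent Haar element of $H$. Then
\begin{equation}\label{lift}
\mu_{t+s}=\mu_tP^s,\qquad \|\mu_t-\pi\|_\TV=\big\|\mathrm{Law}(U_t^{(k)})-\pi_k\big\|_\TV .
\end{equation}

Let $(\cF_t)$ be the filtration of the pairs and angles, and define
$$A_s=U_{s-1}^{-1}E_{e_s}U_{s-1},\qquad a_s=\kappa A_s^\p,\qquad \kappa^2=N/D .$$
Given $\cF_{s-1}$, the matrix $A_s$ is uniform on an orthonormal basis of $\g$. In particular, $\Ee[|a_s|^2\mid\cF_{s-1}]=1$. Also, $A_s^TA_s$ is an orthogonal projection of $\R^n$ with conditional mean $\frac2n\mathrm{Id}$.

With the pairs held fixed, write $\partial_s=\partial/\partial\theta_s$. Differentiating \eqref{walk} gives, for $r,s\le m$,
\begin{equation}\label{deriv}
\partial_sU_m=U_mA_s,\qquad \partial_rA_s=\mathbf 1_{\{r<s\}}[A_s,A_r].
\end{equation}
Finally, define $J:\R^m\to\p$ by $Jy=\sum_sy_sa_s$, and let
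$$\Sigma=JJ^T=\sum_{s\le m}a_sa_s^T ,$$
which is a nonnegative operator on $\p$.

\section{Preliminary estimates on one step}\label{S3}

\subsection{Spreading over the coordinates}
We need two measures of localization. For $B\in\g$, set
$$\beta_i(B)=\sum_jB_{ij}^2,\qquad \|B\|_*=\Big(\frac n4\sum_i\beta_i(B)^2\Big)^{1/4}.$$
This is a norm. Since $\sum_i\beta_i(B)=2|B|^2$, we have $|B|\le\|B\|_*\le n^{1/4}|B|$.

For a nonnegative operator $\bB$ on $\g$, set $b_e=\<E_e,\bB E_e\>$ and
$$\Lambda(\bB)^2=N\sum_eb_e^2+3n\sum_i\Big(\sum_{e\ni i}b_e\Big)^2 .$$
The function $\Lambda$ is increasing for the operator order, and $\Lambda(\bB)\ge\tr\bB$.

\begin{lemma}\label{L:spread}
Let $R$ have the law of $R_1$. Then
\begin{align}
\Ee\|\Ad(R)B\|_*^2&\le\Big(1-\frac1{4n}\Big)\|B\|_*^2+\frac1n|B|^2,\label{spread1}\\
\Ee\,\Lambda\big(\Ad(R)\bB\Ad(R)^{-1}\big)^2&\le\Big(1-\frac1{4n}\Big)\Lambda(\bB)^2+\frac{24}n(\tr\bB)^2.\label{spread2}
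\end{align}
\end{lemma}

\begin{proof}
Consider a nonnegative $2\times2$ matrix with diagonal $(x,y)$ and off-diagonal entry $z$, and conjugate it by a uniform rotation. The new diagonal entries are $\frac{x+y}2\pm(\frac{x-y}2\cos2\theta+z\sin2\theta)$. Since $z^2\le xy$, the expected change in the sum of their squares is
\begin{equation}\label{two}
-\tfrac14(x^2+y^2)+\tfrac12xy+z^2\le-\tfrac14(x^2+y^2)+\tfrac32xy .
\end{equation}
Averaging over pairs, we obtain for every nonnegative $n\times n$ matrix $S$
\begin{equation}\label{diag}
\Ee\sum_i(RSR^T)_{ii}^2\le\Big(1-\frac1{2n}\Big)\sum_iS_{ii}^2+\frac3{4N}(\tr S)^2 .
\end{equation}
With $S=BB^T$, this gives $\Ee\|\Ad(R)B\|_*^4\le(1-\frac1{2n})\|B\|_*^4+\frac2n|B|^4$. Now \eqref{spread1} follows from Jensen's inequality, $\sqrt{1+x}\le1+x/2$ and $|B|\le\|B\|_*$.

For \eqref{spread2}, write $u\wedge v=uv^T-vu^T$. Let $S$ be the matrix of the quadratic form $u\mapsto\sum_l\<u\wedge u_l,\bB(u\wedge u_l)\>$, which does not depend on the orthonormal basis $(u_l)$ of $\R^n$. We have $S_{ii}=\sum_{e\ni i}b_e$ and $\tr S=2\tr\bB$. Conjugating $\bB$ by $\Ad(R)$ replaces $S$ by $RSR^T$, so \eqref{diag} applies to the second sum in $\Lambda^2$.

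A rotation in the plane $\{i,j\}$ rotates the span of $E_{\{i,l\}}$ and $E_{\{j,l\}}$ for each $l\ne i,j$, and fixes the other basis vectors. By \eqref{two}, the expected change of $\sum_eb_e^2$ is therefore at most
$$\frac1N\Big(-\frac{n-2}2\sum_eb_e^2+\frac34\sum_lS_{ll}^2\Big).$$
Multiply this by $N$ and \eqref{diag} by $3n$, and add. Since $(n-2)/(2N)\ge1/(2n)$ and $9n/N\le24/n$, we get \eqref{spread2}.
\end{proof}

\subsection{Adjacent directions}
Write $e'\sim e$ if the two pairs have exactly one common element. For $V:G\to\g$, define
$$|V|_e^2(U)=\sum_{e'\sim e}\<V(U),U^{-1}E_{e'}U\>^2 .$$
The span of $\{E_{e'}:e'\sim e\}$ is preserved by $\Ad(e^{\theta E_e})$. Hence $|V|_e$ is the length of the projection of $V$ onto a subspace which is constant along each circle $\theta\mapsto e^{\theta E_e}U$.

The next lemma shows that a gradient has to vary along these circles, even if only its adjacent components are taken into account.

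\begin{lemma}\label{L:triangle}
Let $f$ be smooth and, for each $e$, let $V^e:G\to\g$ be continuous and $e$-invariant. Then
$$\sum_e\int|\nabla f-V^e|_e^2\ge\frac{n-2}4\int|\nabla f|^2 .$$
\end{lemma}

\begin{proof}
By the preceding observation, the $e$-th integral is smallest when $V^e=\Pi_e\nabla f=\nabla\Pi_ef$. It then equals $\sum_{e'\sim e}\|L_{e'}(1-\Pi_e)f\|_2^2$.

Let $\tau$ be a triangle, that is, the set of the three pairs contained in a triple of indices. It generates a copy of $\SO(3)$, whose Casimir operator $C_\tau=-\sum_{e\in\tau}L_e^2$ commutes with $L_e$ and $\Pi_e$ for $e\in\tau$. Using $L_e\Pi_e=0$, we find
\begin{align*}
\sum_{e\in\tau}\sum_{e'\in\tau\setminus\{e\}}\|L_{e'}(1-\Pi_e)f\|_2^2
&=\sum_{e\in\tau}\<f,(C_\tau+L_e^2-C_\tau\Pi_e)f\>_{L^2}\\
&=\Big\<f,C_\tau\Big(2-\sum_{e\in\tau}\Pi_e\Big)f\Big\>_{L^2}.
\end{align*}

Decompose $L^2(\pi)$ into irreducible representations of this $\SO(3)$. On the trivial representation, $C_\tau=0$. On the spherical harmonics of degree $\ell\ge1$, the three operators $\Pi_e$ project onto the unit zonal harmonics about three orthogonal axes. The pairwise inner products of these harmonics equal the Legendre value $P_\ell(0)\in[-1/2,3/8]$. The largest eigenvalue of $\sum_{e\in\tau}\Pi_e$ is that of their Gram matrix, namely
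$$\max\{1+2P_\ell(0),\,1-P_\ell(0)\}\le7/4 .$$
So the expression above is at least $\frac14\sum_{e\in\tau}\|L_ef\|_2^2$.

It remains to sum over $\tau$. Two adjacent pairs lie in exactly one triangle, and each pair lies in $n-2$ triangles.
\end{proof}

\section{Regularity and ergodicity via Fisher information}\label{S4}

\subsection{Regularity via integration by parts}
In this subsection $n$ exceeds a large absolute constant, and
\begin{equation}\label{m}
m=\lceil C_0\,n(k+\log n)\rceil ,
\end{equation}
where the absolute constant $C_0\ge1$ is fixed in the next proof. In particular, $\max\{D,n\log n\}\le m\le n^3$. All estimates are uniform in $k$ and $g$.

We begin with the small eigenvalues of $\Sigma$. The determinant used below as a potential is a familiar tool in sequential regression; see \cite{LW}.

\begin{proposition}\label{P:gram}
There are absolute constants $C_0$ and $\eta_0\in(0,1)$ such that
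$$\Ee\tr\big[\eta(\eta+\Sigma)^{-1}\big]\le D\sqrt\eta+\frac1n,\qquad 0<\eta\le\eta_0 .$$
\end{proposition}

\begin{proof}
Put $p_0=1/1536$ and $\gamma=182/p_0$, and assume $n\ge2\gamma$. We define \emph{successful} steps recursively. Let $\Sigma_t'$ be the sum of $a_sa_s^T$ over the successful steps $s\le t$, and let $S_t$ be their number. Set $B_t=\eta(\eta+\Sigma_t')^{-1}$, extended by zero on $\h$, and $x_t=\tr B_t$. Step $t$ is declared successful if
$$|a_t|^2\le\frac1{p_0}\qquad\text{and}\qquad\<a_t,B_{t-1}a_t\>\ge\frac{x_{t-1}}{2D}.$$
The operators $B_t$ decrease in $t$. Since $\Sigma'_m\le\Sigma$, it suffices to bound $\Ee x_m$.

(1) Let $\bB_t=\Ad(U_t)B_t\Ad(U_t)^{-1}$ and $\Lambda_t=\Lambda(\bB_t)$. We claim that
\begin{equation}\label{super}
\Ee\big[\Lambda_t(1-\gamma/n)^{S_t-S_{t-1}}\mid\cF_{t-1}\big]\le\Big(1-\frac1{16n}\Big)\Lambda_{t-1}.
\end{equation}
Condition on $\cF_{t-1}$. Abbreviate $\Lambda=\Lambda_{t-1}$ and $x=x_{t-1}$, and let $\Lambda'=\Lambda(\Ad(R_t)\bB_{t-1}\Ad(R_t)^{-1})$. Then $\Lambda_t\le\Lambda'$ and $\Lambda'\ge x$. By \eqref{spread2} and Jensen's inequality,
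$$\Ee\Lambda'\le\Big(1-\frac1{8n}+\frac{12x^2}{n\Lambda^2}\Big)\Lambda .$$
If $\Lambda^2\ge192x^2$, this already gives \eqref{super}.

Suppose that $\Lambda^2<192x^2$, and let $b_e$ be the diagonal entries of $\bB_{t-1}$. The variable $\<a_t,B_{t-1}a_t\>=\kappa^2b_{e_t}$ has mean $x/D$ and second moment at most $\Lambda^2/D^2\le192(x/D)^2$. By the Paley--Zygmund inequality, it is at least $x/(2D)$ with probability at least $2p_0$. By Markov's inequality, $|a_t|^2>1/p_0$ with probability at most $p_0$. Thus step $t$ is successful with probability at least $p_0$. As $\Lambda'\ge x\ge\Lambda/14$, the left side of \eqref{super} is at most
$$\Big(1+\frac{12}n-\frac{\gamma p_0}{14n}\Big)\Lambda=\Big(1-\frac1n\Big)\Lambda .$$
This proves the claim. Since $x_m\le\Lambda_m$ and $\Lambda_0\le n^3$, it follows that
\begin{equation}\label{super2}
\Ee\big[x_m(1-\gamma/n)^{S_m}\big]\le n^3e^{-m/(16n)}.
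\end{equation}

(2) Suppose that $x_m\ge D\sqrt\eta$, so that $x_t\ge D\sqrt\eta$ for all $t\le m$. Each successful step multiplies $\det(1+\Sigma'_t/\eta)$ by
$$1+\<a_t,B_{t-1}a_t\>/\eta\ge1/(2\sqrt\eta).$$
On the other hand, $\tr\Sigma_m'\le S_m/p_0$. The arithmetic--geometric mean inequality then shows that $s=S_m/D$ satisfies
$$(2\sqrt\eta)^{-s}\le1+\frac{s}{p_0\eta}.$$
If $\eta_0$ is a sufficiently small absolute constant, this fails for all $s\ge3$ and $\eta\le\eta_0$. Hence $S_m\le3D$ on the event $\{x_m\ge D\sqrt\eta\}$.

Using \eqref{super2} and $(1-\gamma/n)^{-1}\le e^{2\gamma/n}$, we conclude that
$$\Ee x_m\le D\sqrt\eta+n^3\exp\Big(\frac{6\gamma D}n-\frac m{16n}\Big).$$
Since $D\le nk$, the choice $C_0=96\gamma$ makes the last term at most $1/n$.
\end{proof}

Next we bound the Fisher information of a smoothed version of $\mu_m$.

\begin{proposition}\label{P:fisher}
For all $\sigma>0$ and $0<\eta\le\eta_0$,
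$$I(\mu_mQ_\sigma)\le\min\Big\{\frac D{2\sigma},\ \frac{15\,nm^2}{D\eta^2}+\frac3{2\sigma}\Big(D\sqrt\eta+\frac1n\Big)\Big\}.$$
\end{proposition}

\begin{proof}
(1) The density of $\mu_mQ_\sigma$ is smooth, positive and right $H$-invariant. Let $\phi$ be its logarithm. Let $Z=\xi U_m$, where $\xi$ has density $p_\sigma$ and is independent of the walk. The functions $\Delta\phi$ and $|\nabla\phi|^2$ are right $H$-invariant too, so
\begin{equation}\label{Idual}
I(\mu_mQ_\sigma)=\Ee|\nabla\phi(Z)|^2=-\Ee\Delta\phi(Z).
\end{equation}
Let $(v_\alpha)$ be an orthonormal basis of $\p$, and let $\psi_\alpha=\partial_{v_\alpha}\phi$. Since $\partial_A\phi=0$ for $A\in\h$, we have $\Delta\phi=\sum_\alpha\partial_{v_\alpha}\psi_\alpha$.

Put $\Gamma=(\eta+\Sigma)^{-1}$ and $Y^\alpha=\kappa J^T\Gamma v_\alpha\in\R^m$. Then $\sum_sY^\alpha_sA_s^\p=\Sigma\Gamma v_\alpha$, and so
\begin{equation}\label{split}
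v_\alpha=\sum_sY_s^\alpha A_s+\eta\Gamma v_\alpha-\sum_sY_s^\alpha A_s^\h .
\end{equation}
We treat the derivatives of $\psi_\alpha$ in these three directions separately.
\begin{itemize}
\item By \eqref{deriv}, $(\partial_{A_s}\psi_\alpha)(Z)=\partial_s[\psi_\alpha(Z)]$, and we integrate by parts in $\theta_s$.
\item The derivative along $\eta\Gamma v_\alpha$ is a derivative in $\xi$ along $\Ad(U_m)\eta\Gamma v_\alpha$. This direction does not depend on $\xi$, and we integrate by parts in $\xi$.
\item For $A\in\h$, we have $\partial_A\psi_\alpha=\partial_{[A,v_\alpha]}\phi$.
\end{itemize}
This gives $-\Ee\Delta\phi(Z)=\Ee\<\nabla\phi(Z),\zeta+\zeta'+\omega\>$, where $\zeta,\zeta',\omega\in\p$ are defined by
$$\<\zeta,v_\alpha\>=\sum_s\partial_sY_s^\alpha,\qquad
\<\zeta',v_\alpha\>=\<\nabla\log p_\sigma(\xi),\Ad(U_m)\eta\Gamma v_\alpha\>,$$
$$\omega=\kappa\sum_s[A_s^\h,\Gamma a_s].$$
By \eqref{Idual} and the Cauchy--Schwarz inequality,
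\begin{equation}\label{three}
I(\mu_mQ_\sigma)\le3\big(\Ee|\zeta|^2+\Ee|\zeta'|^2+\Ee|\omega|^2\big).
\end{equation}
If we instead integrate by parts only in $\xi$, along $\Ad(U_m)v_\alpha$, then the same argument and \eqref{heat} give the bound $D/(2\sigma)$.

(2) Since $0\le\eta\Gamma\le1$, \eqref{heat} and Proposition \ref{P:gram} yield
$$\Ee|\zeta'|^2\le\frac1{2\sigma}\Ee\|\eta\Gamma\|_\HS^2\le\frac1{2\sigma}\Big(D\sqrt\eta+\frac1n\Big).$$

(3) For a smooth vector field $Y$ on $\mathbb T^m$, two integrations by parts give
$$\Ee\Big(\sum_s\partial_sY_s\Big)^2=\Ee\sum_{r,s}\partial_rY_s\,\partial_sY_r\le\Ee\sum_{r,s}(\partial_rY_s)^2 .$$
Therefore $\Ee|\zeta|^2\le\kappa^2\sum_r\Ee\|\partial_r(J^T\Gamma)\|_\HS^2$. We have
$$\partial_r(J^T\Gamma)=(1-J^T\Gamma J)(\partial_rJ)^T\Gamma-J^T\Gamma(\partial_rJ)J^T\Gamma ,$$
where $0\le J^T\Gamma J\le1$, $\|\Gamma\|\le1/\eta$ and $\|J^T\Gamma\|^2\le1/(4\eta)$. Hence $\|\partial_r(J^T\Gamma)\|_\HS\le\frac5{4\eta}\|\partial_rJ\|_\HS$.

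For $r<s$, average first over $e_s$ and then over $e_r$. By \eqref{deriv} and \eqref{bracket},
$$\Ee|\partial_ra_s|^2=\kappa^2\sum_\alpha\Ee\<A_s,[A_r,v_\alpha]\>^2
=\frac{\kappa^2}N\sum_\alpha\Ee|[A_r,v_\alpha]|^2=\frac{2(n-2)D\kappa^2}{N^2}.$$
There are at most $m^2/2$ such pairs $(r,s)$, and $\kappa^2=N/D$. Consequently,
$$\Ee|\zeta|^2\le\frac{2nm^2}{D\eta^2}.$$

(4) Let $T=\sum_{s\le m}A_s^TA_s$. We have $A_s^\h=FA_sF$, where $F$ projects onto the last $n-k$ coordinates. Thus $\sum_s(A_s^\h)^TA_s^\h\le FTF$. By \eqref{bracket}, for every unit vector $y\in\p$,
$$\sum_s|[A_s^\h,y]|^2\le2\|T\|\,\|y\|_\HS^2=4\|T\| .$$
Moreover, $\<y,\omega\>=-\kappa\sum_s\<[A_s^\h,y],\Gamma a_s\>$ and $\sum_s|\Gamma a_s|^2=\tr(\Gamma\Sigma\Gamma)\le D/(4\eta)$. Therefore $|\omega|^2\le N\|T\|/\eta$.

To bound $\|T\|$ we use the Golden--Thompson inequality, as in \cite{AW}. The matrix $\exp(A_s^TA_s)=\mathrm{Id}+(e-1)A_s^TA_s$ has conditional mean $(1+2(e-1)/n)\mathrm{Id}$. By induction, $\Ee\tr e^T\le ne^{4m/n}$. Hence $\Ee\|T\|\le\log n+4m/n\le5m/n$, and
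$$\Ee|\omega|^2\le\frac{3nm}{\eta}\le\frac{3nm^2}{D\eta^2}.$$
Inserting the bounds of (2)--(4) into \eqref{three} completes the proof.
\end{proof}

We can now state the regularity of $\mu_m$ in the form that we need.

\begin{theorem}\label{T:reg}
Let $\sigma_0=n^{-58}$. There is an absolute constant $C_1$ such that
$$\Ent(\mu_mQ_{\sigma_0})\le C_1m,\qquad\|\mu_m-\mu_mQ_{\sigma_0}\|_\TV\le4/n .$$
\end{theorem}

\begin{proof}
(1) Put $\sigma_1=D^2/(nm^2)\in[\sigma_0,1/n]$. By \eqref{LSI} and the first bound in Proposition \ref{P:fisher}, $\Ent(\mu_mQ_{1/n})\le D$ and
$$\int_{\sigma_1}^{1/n}I(\mu_mQ_\sigma)\,d\sigma\le D\log(m/D)\le m .$$
For $\sigma\le\sigma_1$, we use the second bound with $\eta=\eta_0(\sigma/\sigma_1)^{1/4}$. Since $nm^2/D=D/\sigma_1$, this gives
$$\int_{\sigma_0}^{\sigma_1}I(\mu_mQ_\sigma)\,d\sigma\le\frac{30D}{\eta_0^2}+12D+\frac{87\log n}{n}.$$
The entropy bound follows from the de Bruijn identity.

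(2) Proposition \ref{P:gram} with $\eta=n^{-6}$ shows that $\Sigma$ has an eigenvalue at most $n^{-6}$ with probability at most $3/n$. Choose a smooth function $\chi_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and satisfies $|\chi_0'|\le2$. Set $\chi=\chi_0(n^{-8}\tr\Sigma^{-1})$, with $\chi=0$ when $\Sigma$ is singular. Then $\chi$ is smooth in the angles, $\Ee(1-\chi)\le3/n$, and $\tr\Sigma^{-1}\le2n^8$ on the support of $\chi$.

Let $\phi$ be smooth and right $H$-invariant, with $|\phi|\le1$. Fix $B\in\g$, and put $v=(U_m^{-1}BU_m)^\p$. On the support of $\chi$, define $Y=\kappa J^T\Sigma^{-1}v$, so that $\sum_sY_sA_s^\p=v$. By \eqref{deriv} and the invariance of $\phi$,
\begin{align*}
\frac d{du}\Ee\big[\chi\,\phi(e^{uB}U_m)\big]
&=\Ee\Big[\chi\sum_sY_s\,\partial_s\big(\phi(e^{uB}U_m)\big)\Big]\\
&=-\Ee\Big[\phi(e^{uB}U_m)\sum_s\partial_s(\chi Y_s)\Big].
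\end{align*}
Crude estimates suffice here. We have $|a_s|\le\kappa\le n$. By \eqref{bracket} and \eqref{deriv}, also $|\partial_ra_s|\le2n$, $\partial_sa_s=0$, $|\partial_sv|\le2|B|$ and $\|\partial_s\Sigma\|\le4n^5$. On the support of $\chi$, it follows that
$$|\partial_s\chi|\le32n^{13},\qquad|Y_s|\le2n^{10}|B|,\qquad|\partial_sY_s|\le20n^{23}|B| .$$
For large $n$, the derivative above is therefore at most $n^{27}|B|$ in absolute value.

Now let $\xi$ be independent of the walk, with density $p_{\sigma_0}$. Write $\xi=e^B$ with $|B|=\dist(\xi,\mathrm{Id})$. By \eqref{heat},
$$|\Ee\phi(\xi U_m)-\Ee\phi(U_m)|\le2\,\Ee(1-\chi)+n^{27}\cdot n\sqrt{\sigma_0}\le7/n .$$
Both $\mu_m$ and $\mu_mQ_{\sigma_0}$ are right $H$-invariant, so the supremum of the left side over $\phi$ is twice their total variation distance.
\end{proof}

\subsection{Ergodicity via Fisher information}
In this subsection $n\ge4$ is arbitrary and $q=1+1/n$. For smooth $h>0$, define
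$$\cI(h)=\int h^{q-2}|\nabla h|^2,\qquad
\cK(h)=\int h(U)^{q-2}\|\Ad(U)\nabla h(U)\|_*^2\,\pi(dU).$$
Then $\cI\le\cK\le\sqrt n\,\cI$. For any norm, the map $(x,V)\mapsto x^{q-2}\|V\|^2$ is jointly convex, because $x^{2-q}$ is concave; compare \cite{Cha}. Hence $\cI$ and $\cK$ are convex. In particular,
\begin{equation}\label{defD}
\cI(h)-\cI(Ph)\ge\cD(h):=\frac1N\sum_e\big(\cI(h)-\cI(\Pi_eh)\big).
\end{equation}

The next proposition is the heart of Theorem \ref{T:Lq}. It expresses a dichotomy. If $h$ is far from constant along a typical circle, then the exponent $q>1$ produces a relative gain of order $1/n$. If $h$ is nearly constant along typical circles, then Lemma \ref{L:triangle} produces the same gain, unless the gradient is localized on a few rows.

\begin{proposition}\label{P:diss}
For every smooth $h>0$ and every $K\ge1$,
$$\cI(h)\le48Kn\,\cD(h)+\frac{48}{\sqrt K}\,\cK(h).$$
\end{proposition}

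\begin{proof}
(1) Put $h_e=\Pi_eh$ and
$$W=h^{q/2-1}\nabla h,\qquad W^e=h_e^{q/2-1}\nabla h_e,\qquad\alpha_e=(h/h_e)^{1-q/2}.$$
Then $W$ is the gradient of $\frac2qh^{q/2}$, and $W^e=\Pi_e(\alpha_eW)$ is $e$-invariant. Expanding the square gives the identity
\begin{equation}\label{identity}
\cI(h)-\cI(h_e)=\int|W-\alpha_eW^e|^2+\int(1-\Pi_e\alpha_e^2)\,|W^e|^2 .
\end{equation}

Let $r=n/(n-1)$. For all $w\ge0$,
$$\frac{w^r-1}r-(w-1)=\int_1^w(x^{r-1}-1)\,dx\ge\frac{(\sqrt w-1)^2}{2n}.$$
Indeed, $x^{r-1}-1\ge(r-1)(1-x^{-1/2})$ for $x\ge1$, and $1-x^{r-1}\ge(r-1)(1-x)$ for $x\le1$. We apply this with $w=\alpha_e^2$. Since $\Pi_e\alpha_e^{2r}=\Pi_e(h/h_e)=1$, we obtain
$$1-\Pi_e\alpha_e^2\ge\frac1{2n}\Pi_e(\alpha_e-1)^2 .$$
In particular, $\Pi_e\alpha_e^2\le1$ and $\Pi_e(\alpha_e-1)^2\le2$. Summing \eqref{identity} over $e$ yields
\begin{equation}\label{twoterms}
\sum_e\int|W-\alpha_eW^e|^2\le N\cD,\qquad\sum_e\int(\alpha_e-1)^2|W^e|^2\le2nN\cD .
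\end{equation}

(2) Consider the $e$-invariant function
$$\Theta_e=\Big(|W^e|_e^2-\frac{2K}n|W^e|^2\Big)_+ .$$
As $\Pi_e\alpha_e^2\le1$, the Cauchy--Schwarz inequality gives $|W^e|_e^2\le\Pi_e|W|_e^2$ and $|W^e|^2\le\Pi_e|W|^2$. Hence
$$\Theta_e\le\Pi_e\Big(|W|_e^2-\frac{2K}n|W|^2\Big)_++\frac{2K}n\big(\Pi_e|W|^2-|W^e|^2\big).$$

Let $B=\Ad(U)W(U)$. For $e=\{i,j\}$, we have $|W|_e^2\le\beta_i(B)+\beta_j(B)$. Using $(x-y)_+\le\min\{x,x^2/(4y)\}$, we get, when $B\ne0$,
$$\sum_i\Big(\beta_i(B)-\frac Kn|B|^2\Big)_+\le\min\Big\{2|B|^2,\frac{\|B\|_*^4}{K|B|^2}\Big\}\le\sqrt{2/K}\,\|B\|_*^2 .$$
Each index belongs to $n-1$ pairs. Therefore
\begin{equation}\label{heavy}
\sum_e\int\Theta_e\le n\sqrt{2/K}\,\cK+\frac{2K}nN\cD .
\end{equation}

(3) Apply Lemma \ref{L:triangle} with $\nabla f=W$ and $V^e=W^e$. By \eqref{twoterms} and \eqref{heavy},
\begin{align*}
\frac{n-2}4\,\cI
&\le2\sum_e\int|W-\alpha_eW^e|^2+2\sum_e\int(\alpha_e-1)^2|W^e|_e^2\\
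&\le2N\cD+\frac{4K}n\sum_e\int(\alpha_e-1)^2|W^e|^2+4\sum_e\int\Theta_e\\
&\le\Big(2+8K+\frac{8K}n\Big)N\cD+4n\sqrt{2/K}\,\cK\\
&\le12KN\cD+\frac{6n}{\sqrt K}\,\cK .
\end{align*}
Since $(n-2)/4\ge n/8$ and $N\le n^2/2$, the proposition follows.
\end{proof}

Localization cannot persist under the walk, and this leads to a contraction.

\begin{theorem}\label{T:contr}
There is an absolute constant $c>0$ such that for all smooth $h>0$ and all $t\ge0$,
$$\cI(P^th)\le\sqrt n\,e^{-ct/n}\,\cI(h).$$
\end{theorem}

\begin{proof}
Let $R$ have the law of $R_1$. We have $Ph(U)=\Ee h(RU)$ and $\nabla Ph(U)=\Ee\nabla h(RU)$. By joint convexity and the substitution $U\mapsto R^{-1}U$,
$$\cK(Ph)\le\int h(U)^{q-2}\,\Ee\|\Ad(R^{-1})\Ad(U)\nabla h(U)\|_*^2\,\pi(dU).$$
Since $R^{-1}$ has the same law as $R$, \eqref{spread1} gives
$$\cK(Ph)\le\Big(1-\frac1{4n}\Big)\cK(h)+\frac1n\cI(h).$$

Take $K=768^2$ and $c=1/(96K)$. By \eqref{defD} and Proposition \ref{P:diss},
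$$\cI(Ph)\le\Big(1-\frac{2c}n\Big)\cI(h)+\frac c{8n}\cK(h).$$
Thus $\mathcal J=\cI+c\cK$ satisfies
$$\mathcal J(Ph)\le\mathcal J(h)-\frac cn\cI(h)-\frac c{8n}\cK(h)\le\Big(1-\frac cn\Big)\mathcal J(h).$$
We iterate this inequality and use $\cI\le\mathcal J\le(1+c\sqrt n)\,\cI\le\sqrt n\,\cI$.
\end{proof}

\section{Proofs of the main results}\label{S5}

\begin{proof}[Proof of Theorem $\ref{T:Lq}$]
For $\sigma>0$, the function $Q_\sigma h$ is smooth and positive, and
$$\frac d{d\sigma}\int(Q_\sigma h)^q=-q(q-1)\,\cI(Q_\sigma h).$$
In $L^q$, it converges to $h$ as $\sigma\to0$ and to $1$ as $\sigma\to\infty$. Hence
$$\int h^q-1=q(q-1)\int_0^\infty\cI(Q_\sigma h)\,d\sigma .$$
The same formula holds for $P^th$. Since $Q_\sigma P^th=P^tQ_\sigma h$, it suffices to apply Theorem \ref{T:contr} under the integral.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{C:warm}$]
Let $\nu=h\pi$. Then $\int h^q\le e^{M/n}$, and $\nu P^t$ has density $P^th$ by reversibility. The inequality $\log x\le n(x^{1/n}-1)$ and Theorem \ref{T:Lq} give
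$$\Ent(\nu P^t)\le n\Big(\int(P^th)^q-1\Big)\le n^{3/2}e^{(M-ct)/n}.$$
Pinsker's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T:mix}$]
(1) \emph{Upper bound.} Let $m$ be given by \eqref{m}, and let $\nu=\mu_mQ_{\sigma_0}=h\pi$ be the measure in Theorem \ref{T:reg}. Put $M=16(C_1m+1)$. Since $\int h(\log h)_+\le\Ent(\nu)+1$, Markov's inequality gives $\nu(h>e^M)\le1/16$.

Let $\nu'$ be $\nu$ conditioned on $\{h\le e^M\}$. Then $\nu'\le e^{M+1}\pi$ and $\|\nu-\nu'\|_\TV\le1/16$. Take $t=\lceil(M+1+4n\log n)/c\rceil$. By \eqref{lift}, Theorem \ref{T:reg} and Corollary \ref{C:warm},
\begin{align*}
\|\mu_{m+t}-\pi\|_\TV&\le\|\mu_m-\nu\|_\TV+\|\nu-\nu'\|_\TV+\|\nu'P^t-\pi\|_\TV\\
&\le\frac4n+\frac1{16}+n^{-5/4}\le\frac14
\end{align*}
for $n\ge n_0$, uniformly in $g$. Hence $t_{n,k}(1/4)\le m+t=O(n(k+\log n))$, with an absolute implied constant. The general case follows from the standard inequality $t_{n,k}(\varepsilon)\le\lceil\log_2(1/\varepsilon)\rceil\,t_{n,k}(1/4)$; see \cite[Chapter 4]{LP}.

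(2) \emph{Lower bound.} If $t<D$, the law of $U_t^{(k)}$ is carried by finitely many smooth images of $\mathbb T^t$. These are $\pi_k$-null, so $t_{n,k}(\varepsilon)\ge D\ge nk/4$.

Now let $t\le\frac14n\log n$, and let $X$ be the number of indices that belong to none of $e_1,\dots,e_t$. For large $n$, we have $\Ee X=n(1-2/n)^t\ge\sqrt n/2$. Two given indices are both avoided with probability
$$\Big(\frac{(n-2)(n-3)}{n(n-1)}\Big)^t\le\Big(1-\frac2n\Big)^{2t}.$$
Thus $\operatorname{Var}X\le\Ee X$, and $\Pp(X=0)\le2/\sqrt n\le1/2$. When $X\ge1$, some row of $U_t^{(k)}$ equals the corresponding row of $g^{(k)}$. This event is $\pi_k$-null, so the distance to $\pi_k$ is at least $1/2$. Therefore $t_{n,k}(\varepsilon)\ge\frac14n\log n$.

Averaging the two lower bounds completes the proof.
\end{proof}

\end{document}
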